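\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\CP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_{\mathrm m}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Nm}{\operatorname{N}}
\newcommand{\Newt}{\operatorname{Newt}}
\newcommand{\divi}{\operatorname{div}}
\newcommand{\spe}{\operatorname{sp}}

\begin{document}
\title[Irrationality of low degree hypersurfaces]{A short proof of the irrationality of low degree hypersurfaces}
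\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the theorem of Lange and Schreieder on the diagonal of very general hypersurfaces, including their bounds for torsion orders.
It rests on Fulton's specialization map, Weil reciprocity and one explicit substitution.
The same argument shows that an integer $m$ which is invertible in the ground field divides the torsion order of a very general hypersurface of degree $d\geq 2m$ and any positive dimension.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth projective variety over a field.
Its torsion order $\Tor(X)$ is the least integer $e\geq 1$ for which there is a relation
\begin{equation}\label{eq:decomposition}
e\cdot\Delta_X=\zeta\times X+Z\in \CH_{\dim X}(X\times X),
\end{equation}
with $\zeta\in\CH_0(X)$ and $Z$ supported on $X\times D$ for some closed $D\subsetneq X$.
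If there is no such $e$, we put $\Tor(X)=\infty$, which counts as divisible by every integer.
A relation with $e=1$ is a decomposition of the diagonal.
One exists whenever $X$ is stably rational, retract rational or $\A^1$-connected, see \cite[\S 7]{Sch-survey} and \cite[Theorem 2.4.3]{AM}.

\subsection{Hypersurfaces}
As in \cite{LS}, we call a hypersurface $X\subset\CP^{N+1}$ of degree $d$ very general if it has an equation whose coefficients are algebraically independent over the prime field.
Throughout, $N\geq 1$.

Following work of Koll\'ar \cite{kollar}, Voisin \cite{voisin}, Colliot-Th\'el\`ene--Pirutka \cite{CTP} and Totaro \cite{totaro}, Schreieder \cite{Sch-JAMS} proved that such an $X$ has no decomposition of the diagonal if $3\leq N\leq 2^{d-2}$ and the characteristic is not $2$.
Lange and Schreieder \cite[Theorem 1.1]{LS} extended this to the range $d\geq 4$, $N\leq (d+1)2^{d-4}$.
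Ottem \cite{ottem} then treated quartic sixfolds, and the bound on $N$ was removed by Hotchkiss \cite{hotchkiss} for $d\geq 5$ and by B\"ohning, von Bothmer, Pirutka and Zhang \cite{BBPZ} for $d\geq 4$.
This paper gives a short proof of the resulting statement.

\begin{theorem}\label{thm:irrational}
Over a field of characteristic $\neq 2$, a very general hypersurface of degree $d\geq 4$ has no decomposition of the diagonal.
In particular, it is not stably rational, not retract rational and not $\A^1$-connected.
\end{theorem}

This follows from the case $m=2$ of our main result.

\begin{theorem}\label{thm:main}
Let $X\subset \CP^{N+1}$ be a very general hypersurface of degree $d$ over a field in which the integer $m\geq 2$ is invertible.
Then $m$ divides $\Tor(X)$ in each of the following cases:
\begin{enumerate}[(a)]
\item $d\geq 2m$;
\item $d\geq m+n$ and $n\leq N\leq n+2^n-2$ for some integer $1\leq n<m$.
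\end{enumerate}
\end{theorem}

Case (b) is essentially due to Schreieder \cite{Sch-torsion}, and we reprove it along the way.
For general $m$, case (a) appears to be new.
Together they contain the strongest form of the theorem of Lange and Schreieder \cite[Theorem 7.1]{LS}, as well as its consequence in characteristic $2$ \cite[Theorem 1.2]{LS}.

\begin{corollary}[Lange--Schreieder]\label{cor:LS}
Let $X\subset\CP^{N+1}$ be a very general hypersurface of degree $d$.
\begin{enumerate}[(1)]
\item Let $m\geq 2$ be invertible in the ground field.
Suppose that $d\geq m+n$ and $N=n+r+s$, where
$$
n\geq 2,\qquad 0\leq r\leq 2^n-2,\qquad 0\leq s\leq\sum_{l=1}^n\binom nl\left\lfloor\frac{n-l}{m}\right\rfloor .
$$
Then $m$ divides $\Tor(X)$.
\item In characteristic $2$, if $d\geq 5$ and $N\leq\frac{d+1}{3}2^{d-4}$, then $X$ has no decomposition of the diagonal.
\end{enumerate}
\end{corollary}

\subsection{Outline of the argument}
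We degenerate an open subset of $X$ to an affine hypersurface
\begin{equation}\label{eq:model}
U=\{c_1y_1^m+\dots+c_ry_r^m+t\,c_0\,g^m=b\}\subset\Gm^n\times\A^r .
\end{equation}
Here $b$ and the $c_j$ are monomials in the coordinates $x_1,\dots,x_n$ of the torus, $g$ is a Laurent polynomial and $t$ is a transcendental constant.
The proof has three parts.

First, \eqref{eq:decomposition} says that $e$ times any point of $X$, over any field extension, is rationally equivalent to a cycle defined over the ground field.
This property passes to open subsets and to smooth points of their degenerations (Section \ref{sec:constant}).

Second, the Steinberg relation forces the symbol $\{x_1,\dots,x_n\}$ to vanish modulo $m$ at the points at infinity of every curve in $U$.
By Weil reciprocity, it can therefore be evaluated on $\CH_0$ of $U$.
If $U$ has the above property, this yields $m\mid e$ (Section \ref{sec:obstruction}).

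Third, the substitution $y\mapsto u+ty$ turns $t^{-m}c\,(y-u)^m+h(y)$ into a polynomial which specializes to $c\,y^m+h(u)$ at $t=0$.
From then on, the monomial $u$ can be used as a variable of degree one (Section \ref{sec:degeneration}).
Repeating this step leads from degree $2m$ to an equation \eqref{eq:model} in any dimension.
The only computation needed is the identity \eqref{eq:key}.

The proof does not use the semi-stable models and the analysis of one-cycles under base change in \cite{LS}.
Nor does it use the alterations, unramified cohomology and vanishing theorems that enter \cite{LS,hotchkiss,BBPZ}.
We never need to know the singular locus of a degeneration or whether its fibres are irreducible, and no low-dimensional case is quoted from the literature.

\begin{remark}
The ingredients have the following sources.
The specialization method is due to \cite{voisin,CTP}.
Its use for non-proper families comes from \cite{LS}, and iterated affine degenerations appear in \cite{LZ}.

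The shape of \eqref{eq:model} and the role of $t$ come from \cite{Sch-JAMS,Sch-torsion}, which build on \cite{HPT}.
Lemma \ref{lem:thin} is a mild extension of Schreieder's relation for Fermat--Pfister forms \cite[\S 4]{Sch-torsion}.
The map in Section \ref{sec:obstruction} is an affine form of Merkurjev's pairing \cite{merkurjev}.
Liang and Xu \cite[\S 3.1]{LX} develop a criterion of the same kind for affine varieties, using symbols, norm forms and convex geometry, and we claim no priority for this mechanism.
They also prove Theorem \ref{thm:irrational} in characteristic $2$.

The first of our substitutions is Mori's degeneration to a cyclic cover \cite{mori}.
The closest precedent for the later ones is \cite[\S 4]{BBPZ}, from which we take two ideas: the $y_j$ arise as normal coordinates along a toric variety, and a product of two different binomial quadrics can produce a coefficient which is not a square.
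In \cite{BBPZ} this is carried out for Segre embeddings of $(\CP^1)^a\times(\CP^2)^b$, by means of tensor flattenings and a weighted blow-up.
We replace that construction by a chain of monomials which are adjoined one at a time, and which works for all $m$.
\end{remark}

\section{Preliminaries}

\subsection{Conventions}
We fix an integer $m\geq 2$ and a characteristic in which $m$ is invertible.
All fields have this characteristic, and $k$ always denotes an algebraically closed field.
For $n,r\geq 1$, the coordinates on $\Gm^n\times\A^r$ are $x=(x_1,\dots,x_n)$ and $y=(y_1,\dots,y_r)$.
A monomial is a product $x_1^{i_1}\cdots x_n^{i_n}$ with exponent vector $(i_1,\dots,i_n)\in\Z^n$.
The Newton polytope $\Newt(g)\subset\R^n$ of a Laurent polynomial $g$ in $x$ is the convex hull of the exponent vectors that occur in $g$.

\subsection{Laurent series}\label{subsec:laurent}
Let $\tilde k$ be an algebraic closure of $k((t))$.
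For a field extension $L/k$ we put
$$
\tilde L:=L((t))\otimes_{k((t))}\tilde k .
$$
A finite extension of $k((t))$, say of degree $\nu$, is totally ramified and of the form $k((s))$.
The elements $1,s,\dots,s^{\nu-1}$ form a basis both of $k((s))$ over $k((t))$ and of $L((s))$ over $L((t))$.
Hence $\tilde L$ is a field, namely the directed union of the fields $L((s))$.
Chow groups and Milnor K-groups commute with such unions.

\subsection{Fulton's specialization map}\label{subsec:fulton}
Let $\mathcal U$ be a flat separated scheme of finite type over a discrete valuation ring, with generic fibre $U_\eta$ and special fibre $U_0$.
By \cite[\S 20.3]{fulton}, there is a homomorphism
$$
\spe\colon\CH_0(U_\eta)\longrightarrow\CH_0(U_0)
$$
which sends the class of a finite subscheme to the class of the special fibre of its schematic closure.
Properness is not required.
Since schematic closure commutes with flat base change, $\spe$ commutes with base change along $k[[s]]\to L[[s]]$.

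\subsection{Milnor K-theory}
We use the following standard facts, see \cite[Chapter 7]{GS} and \cite[\S\S 1--2]{rost}.
The Milnor K-ring $K^M_*(F)$ of a field $F$ is graded commutative.
It satisfies $\{a,1-a\}=0$ for $a\neq 0,1$, and $\{a,a\}=\{a,-1\}$.
If $F\supset k$, then $\{a\}\equiv 0$ modulo $m$ for all $a\in k^*$, in particular for $a=-1$.

Finite extensions $F'/F$ have norm maps $\Nm_{F'/F}$.
They are transitive, and restriction followed by the norm is multiplication by $[F':F]$.
A discrete valuation $v$ of $F$ has a residue map $\partial_v\colon K^M_{n+1}(F)\to K_n^M(\kappa(v))$.
It factors through the K-group of the completion, and
\begin{equation}\label{eq:residue}
\partial_v\{\varphi,a_1,\dots,a_n\}=v(\varphi)\cdot\{\bar a_1,\dots,\bar a_n\}
\end{equation}
if the $a_i$ are units.
Finally, let $F$ be the function field of an integral curve over a field $L$.
Weil reciprocity \cite[Proposition 2.2]{rost} states that
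\begin{equation}\label{eq:weil}
\sum_v\Nm_{\kappa(v)/L}(\partial_v\gamma)=0\qquad\text{for all }\gamma\in K^M_{n+1}(F),
\end{equation}
where $v$ runs through the normalized discrete valuations of $F$ that are trivial on $L$.

\section{Torsion orders and affine hypersurfaces}\label{sec:constant}

For $f\in k[x^{\pm1},y]$, let $U_f\subset(\Gm^n\times\A^r)_k$ be the subscheme $\{f=0\}$.
A point of $U_f$ is simple if some partial derivative of $f$ does not vanish there.

\begin{definition}
Let $e\geq 1$.
We say that $f\in k[x^{\pm1},y]$ is $e$-constant if, for every field extension $L/k$ and every simple point $P\in U_f(L)$, the class $e[P]$ lies in the image of $\CH_0(U_f)\to\CH_0(U_f\times_kL)$.
\end{definition}

This property is invariant under automorphisms of $(\Gm^n\times\A^r)_k$.
It is also preserved by specialization.

\begin{lemma}\label{lem:specialize}
Let $f\in k[[t]][x^{\pm1},y]$ have reduction $f_0$ modulo $t$.
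If $f$ is $e$-constant over $\tilde k$, then $f_0$ is $e$-constant over $k$.
\end{lemma}

\begin{proof}
Let $P\in U_{f_0}(L)$ be simple.
Then $f_0\neq 0$, so the $k[[t]]$-scheme $\mathcal U=\{f=0\}$ is flat.
By Hensel's lemma, $P$ lifts to an $L[[t]]$-point of $\mathcal U$, and the generic point $P'$ of the lift is simple.
By assumption, $e[P']=\zeta_{\tilde L}$ in $\CH_0(\mathcal U_{\tilde L})$ for some $\zeta\in\CH_0(\mathcal U_{\tilde k})$.
By Section \ref{subsec:laurent}, there is a finite extension $k((s))$ of $k((t))$ such that $\zeta$ is defined over $k((s))$ and the equality holds over $L((s))$.
Specializing over $L[[s]]$ gives $e[P]=\spe(\zeta)_L$, where $\spe(\zeta)\in\CH_0(U_{f_0})$.
\end{proof}

\begin{lemma}\label{lem:start}
Let $X\subset\CP^{N+1}$ be a very general hypersurface of degree $d$ over some field, with $e=\Tor(X)<\infty$.
Let $n+r=N+1$.
Then, for every algebraically closed field $k$, every $f\in k[x,y]$ of degree at most $d$ is $e$-constant.
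\end{lemma}

\begin{proof}
The equation of $X$ defines a hypersurface $X_1$ over an algebraic closure $k_1$ of the field generated by its coefficients.
A relation \eqref{eq:decomposition} holds for $X_1$ over some finitely generated extension of $k_1$.
Spreading it out over a smooth $k_1$-variety and restricting to a general closed point, we get such a relation over $k_1$.
Every very general hypersurface of degree $d$ and dimension $N$ over an algebraically closed field is a base change of $X_1$.
Hence it satisfies \eqref{eq:decomposition} with the same $e$.

Regard $f$ as a polynomial of degree $d$, some of whose coefficients may be zero.
As $tk[[t]]$ is uncountable, we can successively add elements of it to all these coefficients so that they become algebraically independent over the prime field.
Let $f'$ be the resulting polynomial.
Then $U_{f'}$ is open in a very general, hence smooth, hypersurface $X'\subset\CP^{N+1}_{\tilde k}$.

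Let $L/\tilde k$ be a field extension and $P\in X'(L)$.
We let the relation \eqref{eq:decomposition} for $X'$ act on $[P]$ as a correspondence.
The cycle $Z$ acts as zero, because $[P]$ can be moved away from $D_L$ on the smooth variety $X'_L$.
So $e[P]=\zeta_L$.
Restricting to $U_{f'}$ shows that $f'$ is $e$-constant, and Lemma \ref{lem:specialize} gives the same for $f$.
\end{proof}

\section{Obstruction map}\label{sec:obstruction}

\begin{definition}
A finite set $S$ of monomials is thin if, for any two distinct $c,c'\in S$, the last variable that occurs in $c/c'$ has exponent $\pm1$.
\end{definition}

\begin{example}\label{ex:thin}
Subsets of thin sets are thin.
The $2^n$ monomials with exponents in $\{0,1\}$ form a thin set.
The set
$$
\{1,\ x_1,\dots,x_{n-1}\}\cup\{x_n,\ x_n/x_1,\dots,x_n/x_{n-1}\}
$$
is thin as well.
Indeed, a quotient of members of different halves contains $x_n^{\pm1}$, and a quotient within one half is of the form $x_i^{\pm1}$ or $x_i/x_j$.
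\end{example}

\begin{theorem}\label{thm:obstruction}
Let $c_0,\dots,c_r$ be distinct monomials that form a thin set, and let $g$ be the sum of a thin set of monomials.
Let $b$ be a monomial such that
\begin{enumerate}[(1)]
\item the exponent vector of $b/c_0$ lies in the interior of $m\cdot\Newt(g)\subset\R^n$;
\item $b/c_1$ is the $m$-th power of a monomial.
\end{enumerate}
If the polynomial
$$
f=c_1y_1^m+\dots+c_ry_r^m+t\,c_0\,g^m-b\in\tilde k[x^{\pm1},y]
$$
is $e$-constant, then $m$ divides $e$.
\end{theorem}

\subsection{Thin sums}
The proof rests on the fact that a nonzero symbol prevents cancellation in sums indexed by a thin set.

\begin{lemma}\label{lem:thin}
Let $F\supset k$ be a field and let $x_1,\dots,x_n\in F^*$ be such that $\alpha=\{x_1,\dots,x_n\}$ is nonzero in $K^M_n(F)/m$.
Let $S\neq\emptyset$ be a thin set of monomials and let
$$
a=\sum_{c\in S}c(x)\,y_c^m\qquad\text{with }y_c\in F^* .
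$$
\begin{enumerate}[(1)]
\item We have $a\neq 0$, and $\alpha\cdot\{a\}=0$ in $K^M_{n+1}(F)/m$.
\item If $F$ is complete for a discrete valuation $v$ that is trivial on $k$, then $v(a)=\min_{c\in S}v(c(x)y_c^m)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We prove (1) by induction on $n\geq 0$.
For $n=0$, the element $a$ is a nonzero $m$-th power.
Let $n\geq 1$ and put $\beta=\{x_1,\dots,x_{n-1}\}$, which is nonzero modulo $m$.
The exponents of $x_n$ in $S$ take one value or two consecutive values.
Since $\alpha\cdot\{x_n\}=0$, we may divide $a$ by a power of $x_n$.
We may thus assume that $a=a'$ or $a=a'+x_na''$, where $a'$ and $a''$ are sums of the same kind for $x_1,\dots,x_{n-1}$.
By induction, $a'$ and $a''$ are nonzero and $\beta\cdot\{a'\}=\beta\cdot\{a''\}=0$.
This settles the case $a=a'$.
In the other case, put $q=-x_na''/a'$.
Then $\alpha=\beta\cdot\{q\}$, and so $q\neq 1$.
Hence $a=a'(1-q)\neq 0$ and
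$$
\alpha\cdot\{a\}=\beta\cdot\{q,a'\}+\beta\cdot\{q,1-q\}=0 .
$$

For (2), suppose that $v(a)>v(a_c)$ for some summand $a_c=c(x)y_c^m$.
By Hensel's lemma, $1-a/a_c=\lambda^m$ with $\lambda\in F^*$.
Replacing $y_c$ by $\lambda y_c$ makes the sum zero, which contradicts (1).
\end{proof}

\subsection{Proof of Theorem \ref{thm:obstruction}}

\begin{proof}[Proof of Theorem \ref{thm:obstruction}]
Let $U=U_f$ and let $L/\tilde k$ be a field extension.
We define a homomorphism on the group of zero-cycles of $U_L$ by
$$
\Psi_L\colon Z_0(U_L)\longrightarrow K_n^M(L)/m,\qquad
[Q]\longmapsto\Nm_{\kappa(Q)/L}\{x_1(Q),\dots,x_n(Q)\}.
$$
It vanishes on cycles that come from $U$, because $\tilde k$ is algebraically closed.

\smallskip
\textbf{Step 1.}
Let $C\subset U_L$ be an integral closed curve, and let $v$ be a discrete valuation of $L(C)$ that is trivial on $L$ and has no centre on $C$.
We show that $\{x_1,\dots,x_n\}$ vanishes modulo $m$ over the completion $F$ of $L(C)$ at $v$.

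Assume that it does not.
Let $w\colon\R^n\to\R$ be the linear form with coefficients $v(x_1),\dots,v(x_n)$.
By Lemma \ref{lem:thin}, $g$ is nonzero in $F$ and $v(g)$ is the minimum of $w$ on $\Newt(g)$.
The constant $t$ is an $m$-th power in $\tilde k$, and $v(t)=0$.
So the lemma also applies to the nonzero terms of $b=tc_0g^m+\sum c_jy_j^m$, and gives
\begin{equation}\label{eq:min}
v(b)=\min\{v(c_0g^m),\,v(c_1y_1^m),\dots,v(c_ry_r^m)\}.
\end{equation}
In particular, $v(b/c_0)\leq m\,v(g)$.
By assumption (1), this says that $w$ attains its minimum on $m\cdot\Newt(g)$ at an interior point.
Hence $w=0$, that is, all $x_i$ are units.
Now \eqref{eq:min} shows that $v(y_j)\geq 0$ for all $j$.
Thus $v$ has a centre on the affine curve $C$, a contradiction.

\smallskip
\textbf{Step 2.}
We show that $\Psi_L$ factors through $\CH_0(U_L)$.

Let $C$ be as above and let $\varphi\in L(C)^*$.
By \cite[Example 1.2.3]{fulton},
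$$
\divi(\varphi)=\sum_v v(\varphi)\,[\kappa(v):\kappa(Q_v)]\,[Q_v],
$$
where $v$ runs through the normalized discrete valuations of $L(C)/L$ that have a centre $Q_v$ on $C$.
By \eqref{eq:residue} and the properties of the norm,
$$
\Psi_L(\divi(\varphi))=\sum_v\Nm_{\kappa(v)/L}\bigl(\partial_v\{\varphi,x_1,\dots,x_n\}\bigr).
$$
By Step 1, this sum does not change if we include the valuations without a centre on $C$.
It therefore vanishes by \eqref{eq:weil}.

\smallskip
\textbf{Step 3.}
We exhibit a simple point whose image has order $m$.

Let $E=k(x_1,\dots,x_n)$ be the rational function field and let $L=\tilde E\supset\tilde k$.
By assumption (2) and Hensel's lemma, there is a unit $\eta\in E[[t]]$ with
$$
\eta^m=\frac{b}{c_1}\left(1-t\,\frac{c_0g^m}{b}\right).
$$
Then $P=(x_1,\dots,x_n,\eta,0,\dots,0)$ lies in $U(L)$.
It is simple, because $\partial f/\partial y_1$ takes the value $mc_1\eta^{m-1}\neq 0$ at $P$.
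As $f$ is $e$-constant, Step 2 gives
$$
e\cdot\{x_1,\dots,x_n\}=\Psi_L(e[P])=0\in K^M_n(L)/m .
$$
This relation already holds over one of the fields $E((s))$.
We multiply it by $\{s\}$ and take residues successively along $s,x_1,\dots,x_n$.
The result is $e=0$ in $K_0^M(k)/m=\Z/m$.
\end{proof}

\section{Adjoining monomials}\label{sec:degeneration}

The next proposition allows us to treat suitable monomials $u_1,\dots,u_r$ as if they had degree one.

\begin{proposition}\label{prop:degeneration}
Let $X$, $d$, $e$, $n$ and $r$ be as in Lemma \ref{lem:start}.
For $1\leq j\leq r$, let $a_j,c_j,u_j$ be monomials, and assume that
\begin{equation}\label{eq:hypothesis}
c_j\,a_j^m\,(y_j-u_j)^m=q_j(x,u_1,\dots,u_{j-1},y_j)
\end{equation}
for some $q_j\in\Z[x,y_1,\dots,y_j]$ of degree at most $d$.
Then, for every algebraically closed field $k$ and every $h\in k[x,y]$ of degree at most $d$, the polynomial
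$$
c_1y_1^m+\dots+c_ry_r^m+h(x,u_1,\dots,u_r)
$$
is $e$-constant.
\end{proposition}

\begin{proof}
We show by induction on $0\leq j\leq r$ that
$$
f_j(h):=c_1y_1^m+\dots+c_jy_j^m+h(x,u_1,\dots,u_j,y_{j+1},\dots,y_r)
$$
is $e$-constant for all $k$ and all $h\in k[x,y]$ of degree at most $d$.
For $j=0$, this is Lemma \ref{lem:start}.
Let $j\geq 1$.
By induction, $f_{j-1}(h+t^{-m}q_j)$ is $e$-constant over $\tilde k$.
By \eqref{eq:hypothesis}, the automorphism $y_j\mapsto u_j+ty_j/a_j$ of $(\Gm^n\times\A^r)_{\tilde k}$ transforms this polynomial into
$$
c_1y_1^m+\dots+c_jy_j^m+h(x,u_1,\dots,u_{j-1},\,u_j+ty_j/a_j,\,y_{j+1},\dots,y_r).
$$
The latter has coefficients in $k[t]$ and reduces to $f_j(h)$ modulo $t$.
We conclude by Lemma \ref{lem:specialize}.
\end{proof}

\section{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $e=\Tor(X)$ is finite.
Let $k$ be an algebraic closure of the prime field.

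\smallskip
\textbf{Case (b).}
Put $r=N+1-n$, so that $1\leq r\leq 2^n-1$.
Choose distinct monomials $c_0,\dots,c_r$ with exponents in $\{0,1\}$ such that $c_0=1$ and $c_1=x_1\cdots x_n$.
Let $b=c_1$ and $g=1+x_1+\dots+x_n$.
Since $n<m$, the point $(1,\dots,1)$ lies in the interior of the simplex $m\cdot\Newt(g)$.
So these data satisfy the assumptions of Theorem \ref{thm:obstruction}.
The polynomial $f$ in that theorem lies in $\tilde k[x,y]$ and has degree $m+n\leq d$.
It is $e$-constant by Lemma \ref{lem:start}, and so $m\mid e$.

\smallskip
\textbf{Case (a).}
If $N=1$, we are in case (b) with $n=1$.
Otherwise, choose $l\geq 1$ with $3l-1\leq N\leq 3l+1$, and put $n=l+1$ and $r=N-l$.
Then $n+r=N+1$ and $2l-1\leq r\leq 2l+1$.
We rename the coordinates $(x_1,\dots,x_n)$ as $(p_1,\dots,p_l,z)$ and set $p_0=p_{l+1}=1$.
Let $c_0=z$ and $u_0=p_1$, and for $1\leq j\leq 2l+1$ define
$$
\begin{array}{l|ccc}
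 & a_j & c_j & u_j\\ \hline
j=2i-1\ & \ p_i\ & \ p_{i-1}\ & \ z/p_i\\
j=2i & 1 & z/p_i & \ p_ip_{i+1}
\end{array}
$$
Then
\begin{equation}\label{eq:key}
c_j\,a_j^m\,(y_j-u_j)^m=
\begin{cases}
(p_iy_j-z)^{m-1}\,(u_{j-1}y_j-zp_{i-1}) & \text{if } j=2i-1,\\
(y_j-p_ip_{i+1})^{m-1}\,(u_{j-1}y_j-zp_{i+1}) & \text{if } j=2i.
\end{cases}
\end{equation}
The right hand side is a product of $m$ polynomials of degree at most two in $p_1,\dots,p_l$, $z$, $u_{j-1}$ and $y_j$.
As $2m\leq d$, and as $u_0$ is one of the coordinates, \eqref{eq:hypothesis} holds for all $1\leq j\leq r$.

Let $b=z^m$ and
$$
g=c_0+c_1+\dots+c_{2l+1}=1+z+\sum_{i=1}^l\left(p_i+\frac z{p_i}\right).
$$
Since $z/p_i=u_{2i-1}$ and $2l-1\leq r$, we can write $tzg^m-z^m$ as a polynomial of degree $m+1\leq d$ in $x,u_1,\dots,u_r$ with coefficients in $\tilde k$.
Proposition \ref{prop:degeneration}, applied over the field $\tilde k$, shows that
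$$
f=c_1y_1^m+\dots+c_ry_r^m+t\,z\,g^m-z^m
$$
is $e$-constant.

It remains to check the assumptions of Theorem \ref{thm:obstruction}.
The monomials $c_0,\dots,c_{2l+1}$ are $z,\,1,\,z/p_1,\,p_1,\dots,z/p_l,\,p_l$.
They are distinct and form a thin set by Example \ref{ex:thin}.
Next, $b/c_1=z^m$ is an $m$-th power.
Finally, let $\epsilon_1,\dots,\epsilon_l,\epsilon$ be the exponent vectors of $p_1,\dots,p_l,z$.
Then $\Newt(g)$ is the $n$-dimensional cross-polytope with centre $\epsilon/2$ and vertices
$$
\epsilon/2\pm\epsilon/2,\qquad \epsilon/2\pm(\epsilon_i-\epsilon/2)\quad(1\leq i\leq l).
$$
Its interior contains the open segment between the opposite vertices $0$ and $\epsilon$.
So the exponent vector $(m-1)\epsilon$ of $b/c_0$ lies in the interior of $m\cdot\Newt(g)$.
Theorem \ref{thm:obstruction} now gives $m\mid e$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:irrational}]
By case (a) of Theorem \ref{thm:main} with $m=2$, the torsion order is even or infinite.
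\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:LS}]
Consider (1).
If $n\geq m$, then $d\geq 2m$ and case (a) of Theorem \ref{thm:main} applies.
If $n<m$, then every term in the bound for $s$ is zero.
Hence $s=0$, and case (b) applies.

For (2), take $m=3$.
If $d\geq 6$, we are in case (a).
If $d=5$, then $N\leq 4$, and we are in case (b), with $n=1$ for $N=1$ and $n=2$ for $2\leq N\leq 4$.
\end{proof}

\end{document}
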